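\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cD}{\mathcal D}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}

\title{Core collapse for the Landau equation with self-gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Landau--Coulomb equation in three dimensions coupled to its own gravitational field. For the orbit-averaged equation of stellar dynamics, we prove that every solution breaks down in finite time. The lifespan is bounded in terms of the initial mass, energy and entropy. For the full gravitational Vlasov--Poisson--Landau system, we prove that every solution with negative energy is unbounded, in finite or infinite time, with no assumption of symmetry. It exceeds any given level within a number of relaxation times that does not depend on the collision frequency. These results are rigorous forms of the gravothermal catastrophe.
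\end{abstract}

\maketitle

\section{Introduction}

The Landau operator describes encounters between particles that interact by an inverse square force. It does not see the sign of the force, so it applies to stars as well as to electrons. It is given by
\[ Q(f) = \dv_v \big( A[f] \nabla_v f - b[f] f \big), \qquad A[f] = a *_v f, \quad b[f] = \dv_v A[f], \quad a(z) = \frac{|z|^2 I - z\otimes z}{8\pi |z|^3}. \]
Guillen and Silvestre \cite{GS} proved that the space-homogeneous equation $f_t = Q(f)$ does not blow up. The natural next question is whether collisions can concentrate a solution once it depends on position. We study it for a cluster of stars. The density $f(t,x,v)\ge 0$, with $x,v \in \R^3$, solves the gravitational Vlasov--Poisson--Landau system
\begin{equation} \label{e:vpl}
\partial_t f + v\cdot \nabla_x f - \nabla \Phi \cdot \nabla_v f = \eps Q(f), \qquad \Phi = -\frac1{4\pi|x|} * \rho, \qquad \rho = \int_{\R^3} f \dd v.
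\end{equation}
For a cluster of $N$ stars, $\eps$ is of order $\log N/N$, and $1/\eps$ is the scale of the relaxation time. The mass $M$ and the energy $E = K+W$ are conserved, where
\[ M = \iint f \dd v \dd x, \qquad K = \frac12 \iint |v|^2 f \dd v \dd x, \qquad W = \frac12 \int \rho \Phi \dd x = -\frac12 \int |\nabla \Phi|^2 \dd x. \]

Since $\eps$ is very small, the standard model for a spherical cluster is the \emph{orbit-averaged} form of \eqref{e:vpl}; see \cite{Henon,Cohn79,Cohn80} and \cite[Chapter 7]{BT}. Time is measured in units of $1/\eps$. One assumes that $f = F(t,e,L)$, where $e = |v|^2/2 + \Phi(t,x)$ and $L = |x\times v|$, and that $F=0$ for $e \ge 0$. The equation is
\begin{equation} \label{e:oa}
\iint \psi(e,L) \big( \partial_t f - Q(f) \big) \dd v \dd x = 0 \qquad \text{for all $\psi$ that vanish for $e \ge 0$.}
\end{equation}
In the isotropic model, $F$ and $\psi$ depend on $e$ and not on $L$. If $q(t,e)$ is the volume of the set $\{|v|^2/2+\Phi < e\}$, then \eqref{e:oa} becomes H\'enon's equation
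\begin{equation} \label{e:henon}
\partial_e q\, \partial_t F - \partial_t q\, \partial_e F = \partial_e \int \min\{q(e),q(e_*)\} \big( F(e_*) \partial_e F(e) - F(e) \partial_e F(e_*) \big) \dd e_*.
\end{equation}
With $q = \frac{4\pi}3 (2e)^{3/2}$ on $e>0$, this would be the radial case of the equation in \cite{GS}. The self-consistent choice of $q$ reverses the conclusion.

We use only a few properties of \eqref{e:oa} and \eqref{e:henon}, and we take them as the definition of solution.

\begin{defn} \label{d:sol}
An \emph{equilibrium} is a bounded function $f \ge 0$ on $\R^6$, not identically zero, with finite mass and kinetic energy, such that
\[ v\cdot \nabla_x f - \nabla\Phi\cdot\nabla_v f = 0, \qquad f(x,-v) = f(x,v), \qquad f = 0 \ \text{ where } |v|^2/2+\Phi \ge 0. \]
An \emph{orbit-averaged solution} on $[0,T]$ is a bounded function $f(t,x,v)$, with $f(t,x,\cdot) \in H^1(\R^3)$ for a.e.\ $(t,x)$, that has the following properties.
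\begin{itemize}
\item[(i)] $f(t)$ is an equilibrium for every $t$.
\item[(ii)] The mass and the energy of $f(t)$ do not exceed those of $f_0 = f(0)$.
\item[(iii)] For every convex $\eta \in C^2([0,\infty))$ with $\eta(0)=\eta'(0)=0$, and $\Gamma(s) = \int_0^s \sigma \eta''(\sigma) \dd\sigma$, the following inequality holds for all $t$, with $\eps=1$:
\begin{equation} \label{e:casimir}
\iint \eta(f(t)) + \eps \int_0^t \!\! \iint \eta''(f) A[f]\nabla_v f\cdot\nabla_v f \le \iint \eta(f_0) + \eps\int_0^t \!\! \iint f\, \Gamma(f).
\end{equation}
\end{itemize}
\end{defn}

For regular solutions of \eqref{e:oa} or \eqref{e:henon}, property (i) is part of the model. The mass cannot increase, since stars may leave through $e=0$ but none come in. The test function $\min(e,0)$ gives the conservation of energy, and $\eta'(F)$ gives equality in \eqref{e:casimir}.

Every equilibrium has negative energy (Lemma \ref{l:virial}). For any $f_0$ with mass $M$ and energy $E<0$, we set
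\begin{equation} \label{e:Tstar}
\lambda_0 := \frac{|E|^{3/2}}{M^{7/2}}, \qquad T_*(f_0) := \frac{C_*}{\lambda_0} \left( 1 + \frac1M \iint f_0 \log\Big(1+\frac{f_0}{\lambda_0}\Big) \dd v \dd x \right).
\end{equation}
Here $C_*$ is a universal constant. The number $1/\lambda_0$ is the relaxation time of a cluster with that mass and energy. We can now state the first theorem.

\begin{thm} \label{t:main}
If $f$ is an orbit-averaged solution on $[0,T]$, then $T \le T_*(f_0)$. In particular, the orbit-averaged Landau equation has no global solution, for any nonzero initial data.
\end{thm}

The second theorem concerns the full system. By a \emph{classical solution} of \eqref{e:vpl} we mean a nonnegative solution that is $C^1$ in time with values in the Schwartz space. The rescaling $s^{-3} f(t,x/s,v/s)$ replaces $\eps$ by $s^3\eps$, so it is no restriction to take $\eps \le 1$.

\begin{thm} \label{t:main2}
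For every $M>0$, $E<0$ and $\Lambda>0$ there is a number $\tau$ with the following property. Let $0<\eps\le1$, and let $f$ be a classical solution of \eqref{e:vpl} on $[0,T]$ with mass at most $M$ and energy at most $E$. If $f \le \Lambda$, then $T \le \tau/\eps$.

In particular, a classical solution with negative energy either ceases to exist in finite time, or satisfies
\[ \limsup_{t\to\infty} \|f(t)\|_{L^\infty(\R^6)} = \infty. \]
\end{thm}

The hypothesis $E<0$ holds for an open set of smooth, compactly supported data. The growth needs both gravity and collisions. For $\eps=0$, such data give global smooth solutions \cite{Pf,LP} whose maximum is constant in time.

The time $T_*$ also limits how long solutions of \eqref{e:vpl} can stay close to equilibria. Unlike $\tau$, it does not depend on any upper bound for the solution.

\begin{cor} \label{c:limit}
Let $\eps_n \to 0$. Let $f_n$ be classical solutions of \eqref{e:vpl} with $\eps=\eps_n$ on $[0,T/\eps_n]$, with the same initial data $f_0$ of negative energy. Suppose that for a.e.\ $t \in (0,T)$ the functions $f_n(t/\eps_n)$ converge in $L^1_\loc(\R^6)$ to an equilibrium, and that their potential energies converge to its potential energy. Then $T \le T_*(f_0)$.
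\end{cor}

\begin{remark}
Several things are not proved here. For \eqref{e:vpl} with a fixed $\eps$, we expect the collapse to take a finite time, but Theorem \ref{t:main2} leaves open growth in infinite time. Our results are a priori statements about all solutions. We do not develop a local existence theory, and we do not derive \eqref{e:oa} from \eqref{e:vpl}. Gravity is essential in the proofs, so they do not settle the regularity problem for the inhomogeneous Landau equation without a field or with a repulsive one.
\end{remark}

\subsection{Historical remarks and references}

Antonov \cite{Antonov} discovered that the entropy of a self-gravitating gas has no global maximum at fixed mass and energy. Lynden-Bell and Wood \cite{LBW} explained the resulting runaway, in which the core loses heat and becomes hotter and denser. They named it the gravothermal catastrophe.

H\'enon \cite{Henon} studied \eqref{e:henon} in 1961 and found a self-similar model with a singular center. Cohn \cite{Cohn79,Cohn80} integrated \eqref{e:oa} and \eqref{e:henon} numerically. In the isotropic model he observed that the central density diverges after about sixteen relaxation times. Self-similar descriptions of the last stage were computed in \cite{LBE,HS}. This \emph{core collapse} is a basic part of the theory of globular clusters \cite{BT}. The evidence for it has been thermodynamic and numerical, and we know of no earlier proof. The absence of an entropy maximizer is not enough by itself. A gas expanding into empty space has none either, and it need not concentrate.

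The mathematical results closest to ours are of three kinds.
\begin{description}
\item[Regularity for the Coulomb operator] The homogeneous equation is globally regular \cite{GS}, and so is the inhomogeneous Landau--Fermi--Dirac equation \cite{GH}. For the inhomogeneous Landau--Coulomb equation, a singularity requires $f$ itself to become unbounded. This essentially excludes the implosions of the Euler equations as a mechanism \cite{GHS}.
\item[Singularities for other operators] Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} constructed implosions for the Landau equation with very hard potentials, far from the Coulomb case. Jang and Kim \cite{JK} studied singularity formation for a Vlasov--Poisson system in which $Q$ is replaced by its isotropic model. That operator does not conserve energy.
\item[Long time behavior by compactness] The study of limits with no entropy dissipation is a classical method. See \cite{Des} for the Boltzmann equation and \cite{BD} for the Vlasov--Poisson--Fokker--Planck system. The proof of Theorem \ref{t:main2} follows this scheme.
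\end{description}

\subsection{Outline of the paper and main ideas in the proof}

Both theorems come from two incompatible estimates on the entropy dissipation. Its integral over $[0,T]$ is at most of order $\log T$, while gravity keeps it bounded below.

Section \ref{s:prelim} collects standard facts. In Section \ref{s:entropy} we prove the upper bound. The usual argument controls the entropy from below through moments in $x$ and $v$, and the orbit-averaged equation gives no direct control of moments in $x$. We truncate the entropy at the level $\lambda=1/T$ instead. The truncated entropy is nonnegative, and it is almost monotone up to time $T$. Truncated entropies were used for the Landau equation by Golse, Gualdani, Imbert and Vasseur \cite{GGIV}, for a different purpose.

The lower bound rests on the fact that an equilibrium contains no stars faster than the escape speed. Its velocity distributions therefore cannot be Maxwellian. In Section \ref{s:ball} we quantify this at each point. We compare the Coulomb kernel with the kernel of Maxwell molecules, as in \cite{DV}, and use two explicit test fields. The estimate degenerates where the gas is cold. The virial identity shows that a fixed part of the energy lies where it is not. In Section \ref{s:static} this gives the scale-invariant inequality
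\[ \text{entropy dissipation} \ \ge \ c\, |E|^{3/2} M^{-5/2} \]
for all equilibria, however concentrated they are. Theorem \ref{t:main} and Corollary \ref{c:limit} follow in Section \ref{s:collapse}.

Solutions of \eqref{e:vpl} need not be close to equilibria. In Section \ref{s:rigidity} we show that no bounded solution of the Vlasov--Poisson system with finite mass and energy can be a local Maxwellian, even for a short time. Section \ref{s:unbounded} deduces Theorem \ref{t:main2} by compactness.

\section{Preliminaries} \label{s:prelim}

We write $g_* = g(v_*)$, $z = v-v_*$ and $\tilde\nabla = \nabla_v - \nabla_{v_*}$. The coefficients of $Q$ satisfy
\begin{equation} \label{e:coef}
\dv_v b[f] = -f, \qquad Q(f) = \partial_{v_i}\partial_{v_j} (A_{ij}[f] f) - 2 \dv_v (b[f] f).
\end{equation}
Classical solutions of \eqref{e:vpl} satisfy \eqref{e:casimir} with equality. To see it, multiply the equation by $\eta'(f)$ and note that $\int \eta''(f) f\, b\cdot\nabla_v f \dd v = \int b \cdot \nabla_v \Gamma(f) \dd v = \int f\,\Gamma(f) \dd v$.

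The entropy dissipation of a function $g \ge 0$ on $\R^3$ is
\[ D(g) := \frac1{4\pi} \iint \frac{ | z \times \tilde\nabla \sqrt{g g_*} |^2}{|z|^3} \dd v \dd v_*. \]
The derivative is taken in the sense of distributions, and $D(g)=+\infty$ if it is not a function. For a function of $(x,v)$ we write $\cD(g) := \int D(g(x,\cdot)) \dd x$. If $\sqrt g \in H^1$ is bounded and has compact support, or if it is a Schwartz function, expanding the square and using \eqref{e:coef} gives
\begin{equation} \label{e:Dexpand}
D(g) = 4\int A[g] \nabla \sqrt g\cdot \nabla\sqrt g \dd v - \int g^2 \dd v.
\end{equation}

A \emph{Maxwellian} is a function $c \exp(-\beta|v-\bar v|^2/2)$ with $c,\beta>0$. The next lemma is classical.

\begin{lemma} \label{l:maxwellian}
Let $g \ge 0$ be bounded and integrable on $\R^3$. If $z\times\tilde\nabla (g g_*) = 0$ in the sense of distributions, then $g$ is zero or a Maxwellian.
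\end{lemma}

\begin{proof}
The hypothesis says that $gg_*$ is invariant under the rotations of $z$ that fix $v+v_*$. These are linear isometries of $\R^6$. Hence the convolution $\tilde g$ of $g$ with a standard Gaussian has the same property. If $g\neq0$, the field $p = \nabla\log \tilde g$ is smooth, and $p(v)-p(v_*)$ is parallel to $v-v_*$. Writing $p(v)-p(0) = \kappa(v) v$, we get $(\kappa(v)-\kappa(v_*))\, v\times v_* = 0$, so $\kappa$ is constant. Thus $\tilde g$ is a Maxwellian. By the Fourier transform, so is $g$.
\end{proof}

\begin{lemma} \label{l:virial}
Every equilibrium satisfies $W=-2K$. Therefore $E=-K<0$ and $\int \rho|\Phi| \dd x = \int|\nabla\Phi|^2 \dd x = 4K$.
\end{lemma}

\begin{proof}
The potential is bounded, because $\rho \in L^1\cap L^{5/3}$. So $f$ has bounded support in $v$. Let $\zeta$ be a smooth cutoff equal to one near the origin, and let $Y(x) = \zeta(x/R)x$. Testing the stationary equation with $Y\cdot v$ and symmetrizing, we get
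\[ \iint f\, v\cdot (DY) v \dd v \dd x = \frac12 \iint \rho(x)\rho(y) \frac{(Y(x)-Y(y))\cdot(x-y)}{4\pi|x-y|^3} \dd x \dd y. \]
The fields $Y$ are uniformly Lipschitz. We let $R\to\infty$ by dominated convergence and obtain $2K=-W$.
\end{proof}

In the last two sections we use two theorems of DiPerna and Lions. Here $J$ is an open interval of times.

\begin{thm}[velocity averaging, \cite{DL1}] \label{t:avg}
Suppose that $(\partial_t + v\cdot\nabla_x) f_n = \sum_{|\alpha|\le2} \partial_v^\alpha h_{n,\alpha}$, with $f_n$ and $h_{n,\alpha}$ bounded in $L^2_\loc(J\times\R^6)$. Then $\int f_n \psi(v) \dd v$ is relatively compact in $L^2_\loc(J\times\R^3)$ for every $\psi\in C_c^\infty(\R^3)$.
\end{thm}

\begin{thm}[renormalization, \cite{DL2}] \label{t:renorm}
Let $\nabla\Phi \in L^1_\loc(J;W^{1,1}_\loc(\R^3))$. If a bounded function $f$ solves
\begin{equation} \label{e:vlasov}
\partial_t f + v\cdot\nabla_x f - \nabla\Phi\cdot\nabla_v f = 0
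\end{equation}
in the sense of distributions, then so does $\gamma(f)$ for every $\gamma\in C^1$.
\end{thm}

By uniform approximation, Theorem \ref{t:renorm} extends to continuous functions $\gamma$.

\section{A truncated entropy} \label{s:entropy}

For $\lambda>0$, we define
\[ G_\lambda(s) := \frac{s^2}{s+\lambda}. \]
This function removes the low values of a density and hardly changes the others:
\begin{equation} \label{e:G}
0 \le s - G_\lambda(s) = \frac{\lambda s}{s+\lambda} \le \min\{\lambda, \sqrt{\lambda s}\}.
\end{equation}

\begin{lemma} \label{l:budget}
Let $f$ be a classical solution of \eqref{e:vpl} on $[0,T]$, or an orbit-averaged solution with $\eps=1$. Suppose that its mass is at most $M$, and let $\lambda = 1/(\eps T)$. Then
\[ \eps\int_0^T \cD(G_\lambda(f)) \dd t \le 12 \iint f_0 \log\Big(1+\frac{f_0}\lambda\Big) \dd v \dd x + 9M. \]
\end{lemma}

\begin{proof}
We apply \eqref{e:casimir} with
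\[ \eta''(s) = \frac{G_\lambda'(s)^2}{G_\lambda(s)} = \frac{(s+2\lambda)^2}{(s+\lambda)^3}. \]
This lies between $1/(s+\lambda)$ and $4/(s+\lambda)$. Integrating twice, we find
\begin{equation} \label{e:eta}
s\log(1+s/\lambda) - s \le \eta(s) \le 4s\log(1+s/\lambda).
\end{equation}
With $y = \lambda/(s+\lambda)$ we have $s\eta''(s) = (1-y)(1+y)^2 \le 1+y$. Hence $\Gamma(s) \le s+\lambda\log(1+s/\lambda)$. Also $G_\lambda(s)^2 \ge s^2-2\lambda s$, by \eqref{e:G}. The quadratic terms cancel, and
\begin{equation} \label{e:cancel}
s\,\Gamma(s) - G_\lambda(s)^2 \le \lambda s\log(1+s/\lambda) + 2\lambda s \le \lambda\,(\eta(s)+3s).
\end{equation}

Let $g = G_\lambda(f)$. The function $\sqrt g = f/\sqrt{f+\lambda}$ is as regular as $f$. Since $g\le f$, we have $A[g]\le A[f]$ as matrices. By the choice of $\eta$ and \eqref{e:Dexpand},
\[ \int \eta''(f) A[f]\nabla_v f\cdot\nabla_v f \dd v = 4\int A[f]\nabla_v\sqrt g\cdot\nabla_v\sqrt g \dd v \ge D(g) + \int g^2 \dd v. \]
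Let
\[ Z(t) := \iint \eta(f(t)) \dd v \dd x + 3M + \eps\int_0^t \cD(g) \dd s. \]
From \eqref{e:casimir} and \eqref{e:cancel}, the function $Z$ is bounded and $Z(t) \le Z(0) + \eps\lambda\int_0^t Z \dd s$. Since $\eps\lambda T=1$, Gr\"onwall's lemma gives $Z(T)\le 3Z(0)$. We conclude using $\eta\ge0$ and \eqref{e:eta}.
\end{proof}

\section{An inequality for functions on a ball} \label{s:ball}

The dissipation vanishes on Maxwellians, which have unbounded support. The next lemma says how much is dissipated by a function that is confined to a ball.

\begin{lemma} \label{l:ball}
Let $g\ge0$ be a bounded even function on $\R^3$, not identically zero, that vanishes for $|v|>w$. Define $n$ and $\theta$ by
\[ n = \int g \dd v, \qquad 3\theta n w^2 = \int |v|^2 g \dd v. \]
Then
\[ D(g) \ge \frac1{50}\, \theta^2 \exp(-2/\theta)\, \frac{n^2}{w^3}. \]
\end{lemma}

\begin{proof}
Both sides scale in the same way, so we take $n=w=1$. We may assume that $D(g)<\infty$. Let $m(z) = |z|^2I-z\otimes z$. For a smooth vector field $X = X(v)$, we consider
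\[ I(X) := \iint g g_*\, \tilde\nabla\cdot\big(m(z)X(v)\big) \dd v \dd v_* = -2\iint \sqrt{gg_*}\, \big(z\times\tilde\nabla\sqrt{gg_*}\big)\cdot(z\times X) \dd v \dd v_*. \]
We have $|z|\le2$ on the support of $gg_*$. The Cauchy--Schwarz inequality gives
\begin{equation} \label{e:CS}
I(X)^2 \le 512\pi\, D(g) \sup_{|v|\le1}|X|^2.
\end{equation}

We can also compute $I(X)$ explicitly. Since $\dv m = -2z$, the first integrand is $gg_*\,(m(z):DX - 4z\cdot X)$. Let $P = \int v\otimes v\, g \dd v$, so that the trace of $P$ is $3\theta$. Integrating in $v_*$ and using that $g$ is even, we obtain
\[ I(X) = \int g \Big( \big(m(v)+3\theta I-P\big):DX - 4v\cdot X \Big) \dd v. \]

Suppose first that $P$ has an eigenvalue larger than $2\theta$. After a rotation, $P_{11}>2\theta$. For $X = (v_1,0,0)$ we get
\[ I(X) = 2(3\theta-P_{11}) - 4P_{11} \le -6\theta. \]
Otherwise $3\theta I-P\ge\theta I$. We then take $X = v\exp(|v|^2/\theta)$, for which
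\[ DX = \exp(|v|^2/\theta)\Big(I+\frac2\theta\, v\otimes v\Big). \]
The matrix $m(v)$ has trace $2|v|^2$ and annihilates $v$. The matrix $3\theta I-P$ has trace $6\theta$. Therefore
\[ I(X) \ge \int g \exp(|v|^2/\theta)\big(2|v|^2 + 6\theta + 2|v|^2 - 4|v|^2\big) \dd v \ge 6\theta. \]
In both cases $|I(X)|\ge6\theta$, and $|X|\le\exp(1/\theta)$ on the unit ball. The lemma follows from \eqref{e:CS}, since $36/(512\pi)>1/50$.
\end{proof}

\section{The entropy dissipation of an equilibrium} \label{s:static}

We now integrate Lemma \ref{l:ball} in space, with $w$ equal to the escape speed. The constants in this section are universal.

\begin{prop} \label{p:static}
There are constants $c_1,c_2\in(0,1)$ with the following property. Let $f$ be an equilibrium with mass at most $M$ and energy at most $E<0$, and let $\lambda_0 = |E|^{3/2}M^{-7/2}$. Then
\[ \cD(G_\lambda(f)) \ge c_2 M\lambda_0 \qquad \text{for all } 0<\lambda\le c_1\lambda_0. \]
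\end{prop}

\begin{proof}
Let $w(x) = \sqrt{2|\Phi(x)|}$. The function $g = G_\lambda(f)$ is even in $v$ and vanishes for $|v|>w(x)$. By Lemma \ref{l:virial},
\[ K\ge|E|, \qquad \int\rho w^2 \dd x = 8K, \qquad \iint|v|^2f \dd v \dd x = 2K. \]

We first estimate the potential. Its norm in weak $L^3$ is at most $CM$. By the Sobolev inequality, $\|\Phi\|_{L^6}^2\le CK$. Thus
\[ |\{|\Phi|>s\}| \le C\min\{M^3s^{-3},\,K^3s^{-6}\}. \]
We multiply by $s^{5/2}$ and integrate, splitting the integral at $s=K/M$. This gives
\begin{equation} \label{e:w7}
\int w^7 \dd x \le CM^{5/2}K^{1/2}.
\end{equation}

Next, we check that the truncation keeps half of the kinetic energy. Using \eqref{e:G}, the Cauchy--Schwarz inequality in $v$ and then in $x$, and \eqref{e:w7}, we get
\[ \iint|v|^2(f-g) \dd v \dd x \le C\sqrt\lambda\int\rho^{1/2}w^{7/2} \dd x \le C\big(\lambda M^{7/2}K^{1/2}\big)^{1/2}. \]
Since $\lambda\le c_1K^{3/2}M^{-7/2}$, this is at most $K$ when $c_1$ is small. Hence $\iint|v|^2g \dd v \dd x\ge K$.

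Let $n(x)\le\rho(x)$ and $\theta(x)$ be the quantities of Lemma \ref{l:ball} for $g(x,\cdot)$, and let $S = \{n>0,\ \theta\ge1/48\}$. The contribution of the complement of $S$ is small:
\[ \int_{S^c}\int|v|^2g \dd v \dd x \le \frac3{48}\int\rho w^2 \dd x = \frac K2. \]
It follows that
\[ \frac K2 \le \int_S n w^2 \dd x \le \Big(\int_S\frac{n^2}{w^3} \dd x\Big)^{1/2}\Big(\int w^7 \dd x\Big)^{1/2}. \]
The function $\theta^2\exp(-2/\theta)$ is increasing, so Lemma \ref{l:ball} applies on $S$ with a universal constant. Together with \eqref{e:w7}, it yields
\[ \cD(g) \ge c\int_S\frac{n^2}{w^3} \dd x \ge c_2\,\frac{K^2}{M^{5/2}K^{1/2}} \ge c_2M\lambda_0. \qedhere \]
\end{proof}

\section{The finite time of collapse} \label{s:collapse}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $M$ and $E$ be the mass and the energy of $f_0$, and let $s=\lambda_0T$. If $s\le1/c_1$ there is nothing to prove, provided that $C_*\ge1/c_1$. Otherwise $\lambda := 1/T\le c_1\lambda_0$, and Proposition \ref{p:static} applies to $f(t)$ at every time. Since $s\ge1$, we have
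\[ \log(1+f_0/\lambda) \le \log s+\log(1+f_0/\lambda_0). \]
Combining Proposition \ref{p:static} with Lemma \ref{l:budget}, we obtain
\begin{equation} \label{e:final}
c_2Ms \le \int_0^T\cD(G_\lambda(f)) \dd t \le 12\iint f_0\log\Big(1+\frac{f_0}{\lambda_0}\Big) \dd v \dd x + 12M\log s + 9M.
\end{equation}
We absorb the logarithm using $12\log s\le c_2s/2+C$. This gives $T\le T_*(f_0)$ for a universal constant $C_*$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:limit}]
Let $f(t)$ be the limit of $f_n(t/\eps_n)$. The mass and the kinetic energy are lower semicontinuous, and the potential energy converges. So the mass and the energy of $f(t)$ are at most those of $f_0$.

Let $\lambda=1/T$, $g_n = G_\lambda(f_n(t/\eps_n))$ and $g=G_\lambda(f(t))$. Then $\sqrt{g_n}\to\sqrt g$ in $L^2_\loc$. Hence $\sqrt{g_ng_{n*}}\to\sqrt{gg_*}$ in $L^1_\loc$, as functions of $(x,v,v_*)$. The functional $\cD$ is the square of a weighted $L^2$ norm of derivatives of these functions. Therefore $\cD(g)\le\liminf\cD(g_n)$.

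We apply Lemma \ref{l:budget} to $f_n$ on $[0,T/\eps_n]$, and then Fatou's lemma. This shows that the limit satisfies the conclusion of Lemma \ref{l:budget} with $\eps=1$. From here the argument is the one that led to \eqref{e:final}.
\end{proof}

\section{Local Maxwellians in their own gravitational field} \label{s:rigidity}

Free transport has solutions with finite mass that are Maxwellian at every point, such as $\exp(-|x-tv|^2-|v|^2)$. The self-consistent field destroys all of them. For smooth solutions this follows from Boltzmann's classical computation of the local Maxwellians in a force field. Our solutions will be weak limits, which might have vacuum or an unbounded temperature. The first two steps below exclude this.

\begin{prop} \label{p:rigid}
Let $0\le f\le\Lambda$ be a function on $J\times\R^6$ such that $\iint(1+|v|^2)f \dd v \dd x$ is bounded in $t$. Suppose that $f$ solves \eqref{e:vlasov} in the sense of distributions, with $\Phi = -(4\pi|x|)^{-1}*\rho$. Suppose also that $f(t,x,\cdot)$ is zero or a Maxwellian for a.e.\ $(t,x)$. Then $f=0$.
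\end{prop}

\begin{proof}
The density $\rho$ is bounded in $L^1\cap L^{5/3}$. Hence $\nabla\Phi$ is bounded in $L^{15/4}\cap W^{1,5/3}_\loc$, and Theorem \ref{t:renorm} applies. The continuity equation holds with a flux that is bounded in $L^1$. So the total mass $\bar M$ is constant, and $\int\zeta\rho \dd x$ is Lipschitz in $t$ for every $\zeta\in C_c^\infty$.

Assume that $\bar M>0$. After shrinking $J$, there are a ball $B_R$ and $c_0>0$ such that
\begin{equation} \label{e:mass}
\int_{B_R}\rho(t,x) \dd x\ge c_0 \qquad \text{for a.e. } t\in J.
\end{equation}

\medskip\noindent\emph{Step 1. The temperature does not depend on $x$.}
Let $\beta(t,x)$ be the parameter of the Maxwellian $f(t,x,\cdot)$, with $\beta=+\infty$ where $\rho=0$. For $s\ge1$, set
\[ h_s(t,x,u) := f(t,x,su)^{1/s^2}. \]
By Theorem \ref{t:renorm},
\[ s^{-1}\partial_th_s + u\cdot\nabla_xh_s - s^{-2}\nabla\Phi\cdot\nabla_uh_s = 0. \]
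The functions $h_s$ are uniformly bounded, and they converge a.e.\ to $h = \exp(-\beta|u|^2/2)$ as $s\to\infty$. Therefore $u\cdot\nabla_xh=0$. We test this equation with $u_i\psi(u)$, where $\psi\ge0$ is a radial bump function, and find
\[ \nabla_x\int|u|^2\psi(u)\exp(-\beta|u|^2/2) \dd u = 0. \]
The integral is strictly decreasing in $\beta\in(0,+\infty]$. Thus $\beta=\beta(t)$. By \eqref{e:mass} it is finite, so $f>0$ almost everywhere.

The kinetic energy is at least $3\bar M/(2\beta)$, so $\beta$ is bounded below. Moreover $\rho\le\Lambda(2\pi/\beta)^{3/2}$. By \eqref{e:mass}, $\beta$ is also bounded above. It follows that $\rho$ and $\nabla\Phi$ are bounded.

\medskip\noindent\emph{Step 2. The logarithm of $f$ is locally bounded.}
Let $H = 1+\log(\Lambda/f)$. If $\bar v(t,x)$ is the center of the Maxwellian, then
\[ H\ge1+\frac\beta2|v-\bar v|^2, \qquad \nabla_vH=\beta(v-\bar v). \]
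Hence $|\nabla_v\sqrt H|\le\sqrt{\beta/2}$. The function $Y_k=\min\{\sqrt H,k\}$ is a continuous function of $f$, so it solves \eqref{e:vlasov}. We obtain
\[ |\nabla_vY_k| + |(\partial_t+v\cdot\nabla_x)Y_k| \le C, \]
with $C$ independent of $k$.

Two points with $t\ne t'$ can be joined by changing the velocity to $u=(x'-x)/(t'-t)$, streaming freely, and changing the velocity again. This gives
\[ |Y_k(t,x,v)-Y_k(t',x',v')| \le C\big(|v-u|+|t-t'|+|u-v'|\big) \]
for a.e.\ pair of points. To justify it, mollify first in $x$ and then, at a much smaller scale, in $(t,v)$. Passing through a third point at a distant time, we see that the oscillation of $Y_k$ on any compact set is bounded independently of $k$. Since $H$ is finite a.e., it is locally bounded. On each compact set $H=Y_k^2$ for large $k$, so $H$ solves \eqref{e:vlasov}.

\medskip\noindent\emph{Step 3. The temperature does not depend on $t$.}
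We write
\[ H = \tfrac12\beta(t)|v|^2 - B(t,x)\cdot v + c(t,x), \]
with $B$ and $c$ locally bounded. Equating the powers of $v$ in \eqref{e:vlasov}, we get
\begin{equation} \label{e:system}
\partial_iB_j+\partial_jB_i = \beta'\delta_{ij}, \qquad \nabla(c-\beta\Phi) = \partial_tB, \qquad \partial_tc+B\cdot\nabla\Phi = 0.
\end{equation}
The first equation implies that $B$ is affine in $x$ and that $\dv B=\frac32\beta'$. In particular $\beta'$ is locally bounded. Using $\Delta\Phi=\rho$, the first two equations give
\[ \Delta c = \beta\rho+\tfrac32\beta'', \qquad \Delta(B\cdot\nabla\Phi) = B\cdot\nabla\rho+\beta'\rho = \dv(B\rho)-\tfrac12\beta'\rho. \]
The Laplacian of the third equation is therefore
\[ \partial_t(\beta\rho)+\dv(B\rho)-\tfrac12\beta'\rho = -\tfrac32\beta'''. \]

We test this identity with $\chi(t)\zeta(x/r)$, where $\chi\in C_c^\infty(J)$ and $\zeta$ is a cutoff equal to one near the origin. Let $r\to\infty$. Since $\rho$ is integrable and $B$ grows linearly, the left-hand side converges to $\frac12\bar M\int\beta'\chi \dd t$. The right-hand side is a constant multiple of $r^3$, so it must vanish. We conclude that $\beta'=0$.

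\medskip\noindent\emph{Step 4. The mass is infinite.}
Now $\nabla_xB$ is antisymmetric. By the second equation in \eqref{e:system}, the Hessian of $c-\beta\Phi$ is both symmetric and antisymmetric. So $\ell := c-\beta\Phi$ is affine in $x$ for a.e.\ $t$. Integrating $f$ in $v$ and recalling that $\Phi\le0$, we find, for some constant $C>0$,
\[ \rho = C\exp\Big(\frac{|B|^2}{2\beta}-\beta\Phi-\ell\Big) \ge C\exp(-\ell). \]
This function is not integrable on $\R^3$, which is a contradiction.
\end{proof}

\section{The unboundedness theorem} \label{s:unbounded}

\begin{proof}[Proof of Theorem \ref{t:main2}]
Suppose that no such $\tau$ exists. Then there are $\eps_n\in(0,1]$ and classical solutions $f_n\le\Lambda$ on $[0,T_n]$, with mass at most $M$ and energy at most $E<0$, such that
\[ \lambda_n := \frac1{\eps_nT_n}\to0. \]
In particular $T_n\to\infty$. The constants below depend only on $M$, $E$ and $\Lambda$.

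\medskip\noindent\emph{Step 1. At every time there is a core.}
The bound $f_n\le\Lambda$ gives $\|\rho_n\|_{L^{5/3}}\le CK_n^{3/5}$. By the Hardy--Littlewood--Sobolev inequality and interpolation,
\[ |W_n| \le C\|\rho_n\|_{L^{6/5}}^2 \le CM^{7/6}\|\rho_n\|_{L^{5/3}}^{5/6} \le CK_n^{1/2}. \]
Since the energy is negative, $K_n\le|W_n|$. Thus $K_n$, $\|\rho_n\|_{L^{5/3}}$ and $\|\nabla\Phi_n\|_{L^2}$ are uniformly bounded.

We also have $|E|\le|W_n|\le\frac12M\|\Phi_n\|_{L^\infty}$. So at each time there is a point $x_0$ where $|\Phi_n(x_0)|\ge|E|/M$. For $0<r<R$, H\"older's inequality gives
\[ \frac{|E|}M \le Cr^{1/5} + \frac1r\int_{B_R(x_0)}\rho_n \dd x + \frac MR. \]
We fix $r$ small and $R$ large. Then $\int_{B_R(x_0)}\rho_n \dd x\ge2c_0$ for some constant $c_0>0$.

\medskip\noindent\emph{Step 2. An interval with little dissipation.}
Let $g_n=G_{\lambda_n}(f_n)$. By Lemma \ref{l:budget},
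\[ \frac1{T_n}\int_0^{T_n}\cD(g_n) \dd t \le \lambda_nM\big(12\log(1+\Lambda/\lambda_n)+9\big)\to0. \]
Hence there are intervals $[t_n,t_n+1]\subset[0,T_n]$ on which the integral of $\cD(g_n)$ tends to zero. We translate in time so that $t_n=0$, and in space so that the point of Step 1 at this time is the origin.

The flux of mass is bounded in $L^1$. So there is an interval $J=(0,\delta)$, independent of $n$, on which
\begin{equation} \label{e:core}
\int_{B_{R+1}}\rho_n(t,x) \dd x\ge c_0.
\end{equation}

\medskip\noindent\emph{Step 3. Passing to the limit.}
Along a subsequence, $\eps_n\to\bar\eps\in[0,1]$ and $f_n$ converges weakly-$*$ in $L^\infty(J\times\R^6)$ to a function $f$. The limit satisfies $0\le f\le\Lambda$, and its mass and kinetic energy are bounded.

Splitting the convolutions at a suitable radius, we have $|A[f_n]|\le C\rho_n^{2/3}$ and $|b[f_n]|\le C\rho_n^{1/3}$. By \eqref{e:coef} and Step 1, Theorem \ref{t:avg} applies. Thus $\int f_n\psi \dd v\to\int f\psi \dd v$ in $L^2_\loc(J\times\R^3)$ for every $\psi\in C_c^\infty$. The bound on the kinetic energy then gives $\rho_n\to\rho$ in $L^1_\loc$. By \eqref{e:core}, $f\ne0$.

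The fields $\nabla\Phi_n$, $A[f_n]$ and $b[f_n]$ converge in $L^1_\loc$ to those generated by $f$. Indeed, the singular part of each kernel is controlled by the bounds on $f_n$ and $\rho_n$. The far part is controlled by the mass. The remaining part converges by the previous paragraph. Therefore $f$ solves \eqref{e:vpl} with $\eps=\bar\eps$, in the sense of distributions.

\medskip\noindent\emph{Step 4. The limit is a local Maxwellian.}
We have $0\le f_n-g_n\le\lambda_n$, so the velocity averages of $g_n$ also converge strongly to those of $f$. Approximating a test function of $(v,v_*)$ by sums of products, we deduce that $g_ng_{n*}\to ff_*$ as distributions in $(t,x,v,v_*)$. On the other hand,
\[ z\times\tilde\nabla(g_ng_{n*}) = 2\sqrt{g_ng_{n*}}\ z\times\tilde\nabla\sqrt{g_ng_{n*}} \to 0 \quad\text{in } L^2_\loc, \]
because $g_n\le\Lambda$ and $\int_J\cD(g_n) \dd t\to0$. Hence $z\times\tilde\nabla(ff_*)=0$ for a.e.\ $(t,x)$. By Lemma \ref{l:maxwellian}, $f(t,x,\cdot)$ is zero or a Maxwellian.

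Consequently $Q(f)=0$, and $f$ solves \eqref{e:vlasov} with its own potential. Proposition \ref{p:rigid} gives $f=0$, which contradicts Step 3.
\end{proof}

\end{document}
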